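# Kähler Manifolds with splitting Tangent Bundle are covered by twisted Products

Claude

*Autonomous unpublished manuscript*

## Introduction

The tangent bundle of a product is a direct sum, and de Rham's theorem gives a converse when the summands are parallel for a complete Kähler metric. Campana and Peternell [CP02] asked what remains true with no condition on the summands.

**Problem.** Let $X$ be a compact Kähler manifold with $T_X=\bigoplus_{i=1}^kE_i$. Is the universal cover $\tilde X$ a product? Does it split *diagonally*, that is, $\tilde X=\prod M_i$ with $E_i=T_{M_i}$?

They treat Fano manifolds of dimension at most 5, threefolds of general type, and uniruled threefolds with $T_X=L\oplus V$. In the last case they find a diagonal splitting unless $L$ comes from a $\mathbb P_1$-bundle.

A diagonal splitting forces every $E_i'=\bigoplus_{j\ne i}E_j$ to be integrable, and Beauville [Be00] conjectured the converse. After partial results in [Be00], [Dr00], [BPT06] and [Hö07], this was proved for $k=2$ in [OA26a]. On rationally connected manifolds integrability is automatic [OA26b]; see [Hö26] for the Fano case. Non-integrable splittings do exist. To our knowledge they have been described globally only when the non-integrable summand has corank one [BPT06]. In arbitrary rank, Höring [Hö08] related them to the rational quotient.

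We describe $\tilde X$ for every splitting, with no assumption on the dimension, the number of summands, their ranks or their integrability.

The answer is a *twisted product*, defined in (0.4). Each factor $M_i$ has a fibration $q_i:M_i^\circ\to Z_i$ on a dense open set, with rationally connected fibres, and a group $G_i$ of automorphisms acting along these fibres. The twist consists of principal $G_i$-bundles $P_i$ with holomorphic connection over $\prod_{j\neq i}M_j$. For $k=2$ the twisted product is $(P_1\times P_2)/(G_1\times G_2)$. If all the connections are flat, it is the ordinary product.

**Theorem.** *Let $X$ be a compact Kähler manifold with $T_X=\bigoplus_{i=1}^k E_i$. Then $\tilde X$, with this splitting, is a twisted product of simply connected manifolds $M_i$ of dimension $\operatorname{rk}E_i$. Moreover:*

1. *The rational quotient of $X$ lifts to a proper submersion from a dense open subset of $\tilde X$ onto $\prod Z_i$. Locally over the base it is isomorphic to $\prod q_i$.*
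2. *$E_i'$ is integrable if and only if $P_i$ is flat. In that case $\tilde X$ is a holomorphic fibre bundle over $M_i$ with relative tangent bundle $E_i'$.*

In particular, the exceptional $\mathbb P_1$-bundles of [CP02] belong to a pattern valid in all ranks.

**Corollary.** *Let $d$ be the dimension of the rational quotient of $X$.*

1. *If $d\le1$, then $\tilde X$ splits diagonally.*
2. *If $k=2$ and one summand is integrable, then it is the relative tangent bundle of a holomorphic fibre bundle structure on $\tilde X$, with simply connected base and fibre.*
3. *If $k=2$, and $d\le3$ or $\dim X\le5$, then one summand is integrable.*

All three bounds are sharp (5.1). In the $\mathbb P_1$-bundle case, [CP02, 2.7 and 2.10] also assert that $\tilde X$ is abstractly a product. The proof uses that flat bundles on curves are nef, which fails in genus at least 2. We check in (5.2) that this assertion cannot be kept.

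Section 1 adapts the continuation argument of [OA26a], replacing its product charts by two initial value problems. Section 2 shows that non-integrability is confined to the rational fibres, and that these fibres can be transported without degenerating. The factors cannot be leaves, so we construct them in Section 3 from paths. In Section 4 we roll $\tilde X$ on $\prod M_i$, in the manner of Cartan's development.

We do not determine which twists arise from compact manifolds. In particular we leave open the following.

**Problem.** If $X$ is simply connected, are all the $P_i$ flat?

## 0. Notations and basic material

**0.1 Notations.**

(1) $X$ is a connected compact Kähler manifold with Kähler form $\omega$ and a holomorphic splitting $T_X=\bigoplus E_i$. For $I\subset\{1,\dots,k\}$, we write $I'$ for the complement and $E_I=\bigoplus_{i\in I}E_i$. Objects on $X$ and their lifts to $\tilde X$ have the same name. The unit disc is $\Delta$.

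(2) An *arc* is the restriction to $[0,1]$ of a holomorphic map defined near $[0,1]$. A *path* is a finite concatenation of arcs, up to parametrisation; $\alpha\beta$ means $\alpha$ followed by $\beta$. A family of paths is *holomorphic* if its arcs depend holomorphically on the parameter. A *backtrack* is a path $\delta\delta^{-1}$.

(3) On a manifold with a splitting $\bigoplus E_i$, for instance a product, an *$i$-path* is a path tangent to $E_i$. A *zigzag* is a concatenation of $i$-paths for various $i$.

**0.2 Lemma.** *Let $N$ be a connected complex manifold with $T_N=\bigoplus E_i$.*

1. *Each $x\in N$ has a neighbourhood $B$ with a holomorphic family of zigzags $\sigma_y$ from $x$ to $y\in B$, where $\sigma_x$ is constant. Hence any two points are joined by a zigzag.*
2. *Each zigzag belongs to a holomorphic family whose origin runs through an open set and whose corners depend biholomorphically on the origin.*
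3. *If $N$ is simply connected, each closed zigzag can be made constant in finitely many steps. A step either inserts or deletes a backtrack, or moves the zigzag in a connected holomorphic family with fixed ends.*

**Proof.** For (1), compose the flows of a local frame adapted to the splitting. For (2), note that a short $i$-arc is a trajectory of a time-dependent section of $E_i$.

For (3), let $\beta$ be an $i$-arc in $B$. The family $\sigma_{\beta(0)}\,\beta|_{[0,\lambda]}\,\sigma_{\beta(\lambda)}^{-1}$ shows that $\sigma_{\beta(0)}\beta$ is equivalent to $\sigma_{\beta(1)}$ under these steps. So the classes of zigzags issuing from a base point form a connected covering of $N$. This covering is trivial. ∎

**0.3 Definition.** A *factor* is a simply connected complex manifold $M_i$ with a dense open set $M_i^\circ$ and a proper submersion $q_i:M_i^\circ\to Z_i$ with rationally connected fibres, possibly points.

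A map from a manifold $T$ to $\operatorname{Aut}(M_i)$ is *holomorphic* if $T\times M_i\to M_i$ is. Let $G_i$ be the group of automorphisms joined to the identity by a path of automorphisms that map every fibre of $q_i$ onto itself.

Principal $G_i$-bundles are defined by holomorphic cocycles. Holomorphic maps from manifolds into them satisfy the identity theorem. A map defined on such a bundle is holomorphic if it carries holomorphic maps from manifolds to holomorphic maps.

A *connection* on a principal $G_i$-bundle over a product is a holomorphic Ehresmann connection on the associated $M_i$-bundle, whose parallel transport exists along all zigzags and respects the $G_i$-structure.

It is equivalent to give an equivariant transport along zigzags which is compatible with concatenation and holomorphic in families. Indeed, in a local trivialisation the transport along a segment $[u,u+v]$ in one factor is holomorphic in $(u,v)$. Its derivative at $v=0$ is a connection form. This form gives back the transport, because an arc of length $\lambda$ differs from its tangent segment by $O(\lambda^2)$.

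**0.4 Definition.** Given factors $M_1,\dots,M_k$, let $M,M^\circ,Z,q,G$ be the products of the $M_i,M_i^\circ,Z_i,q_i,G_i$.

A *twist* consists of principal $G_i$-bundles $P_i$ with connection on $\prod_{j\ne i}M_j$. Over $\prod_{j\neq i}M_j^\circ$, the bundle $P_i$ and its connection are required to be pulled back from $\prod_{j\ne i}Z_j$. The pull-backs of the $P_i$ to $M$ together form a right principal $G$-bundle $P\to M$.

For $g\in G$ choose a path $g_\lambda$ from $1$ to $g$, moving one component at a time. For $p\in P$ over $u\in M$, let $T_gp$ be the transport of $p$ along $g_\lambda u$. This is independent of the path $g_\lambda$ when $u\in M^\circ$, hence for all $u$. So $G$ acts on $P$ by
$$g\cdot p=(T_gp)\,g^{-1}.$$

A manifold $N$ with $T_N=\bigoplus E_i$ is the *twisted product* if there is a holomorphic map $P\to N$ which is a principal bundle for this action and sends horizontal lifts of $i$-paths to $i$-paths.

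**(0.5)** Here is the local form of a twisted product. Take a small open set $B=\prod B_i\subset Z$, and trivialise each $P_i$ over $B_i'=\prod_{j\neq i}B_j$. The horizontal spaces of the associated bundle $B_i'\times M_i$ are $\{v+A_i(v)\}$, where $A_i$ is a 1-form on $B_i'$ with values in $q_i$-vertical vector fields.

On $P=q^{-1}(B)\times G$ the action is $g\cdot(u,h)=(gu,hg^{-1})$, with quotient map $(u,h)\mapsto hu$. So an open subset of $N$ fibres over $Z$, and over $B$ it is $q^{-1}(B)$, with
$$E_j=\Big\{v+\sum_{i\ne j}A_i(q_*v)\ :\ v\in T_{M_j}\Big\}.$$
Thus $E_i'$ is the inverse image of the horizontal distribution under the submersion $q^{-1}(B)\to B_i'\times M_i$. By the identity theorem, *$E_i'$ is integrable if and only if $P_i$ is flat.*

**0.6 Theorem.** *We use the following known results.*

1. [Iv92] *A holomorphic map from a Hartogs figure to a compact Kähler manifold extends meromorphically to the bidisc.*
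2. [Ca04], [GHS03] *There is a meromorphic map from $X$ onto a non-uniruled compact Kähler manifold, the rational quotient. On a dense Zariski open set $X^*$ it is a proper submersion with rationally connected fibres. Rational curves through very general points lie in fibres.*
3. [Ou25, 1.1], [CaP25, 5.2] *On a non-uniruled compact Kähler manifold, every torsion-free quotient of $\Omega^1$ has pseudo-effective determinant.*
4. [De02] *If $L$ is a pseudo-effective line bundle and $0\neq\theta\in H^0(X,\Omega^p_X\otimes L^{-1})$, then the kernel of contraction with $\theta$ is integrable.*
5. [OA26b, 1.1], [Hö07, 1.4] *A rationally connected projective manifold whose tangent bundle is a sum of two subbundles splits diagonally.*

We also use standard facts on rationally connected Kähler manifolds [Ko96]. They are projective and simply connected, they satisfy $H^0(\Omega^1)=H^1(\mathcal O)=0$, and their small deformations are rationally connected. A vector bundle with a holomorphic connection on such a manifold is trivial: it is trivial on rational curves, so its curvature vanishes along very free ones.

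## 1. Boxes

In this section $T_X=E\oplus E'$ is any splitting, with projections $\Pi,\Pi'$.

**1.1 Definition** ([OA26a]). A *box* is a holomorphic map $F(s,t)$ from an open subset of $\mathbb C^2$ to $X$ with $F_s\in E$ and $F_t\in E'$.

With $s=w+z$ and $t=w-z$, this condition reads
$$F_z=(\Pi-\Pi')F_w.\tag{1}$$
Differentiating $F_s=\Pi F_s$ and $F_t=\Pi'F_t$ in a chart of $X$ gives
$$\Pi'F_{st}=(\partial_{F_t}\Pi)F_s,\qquad \Pi F_{st}=(\partial_{F_s}\Pi')F_t.\tag{2}$$
Bott's formula $\nabla_uv=\Pi'[u,v]$ defines a partial connection on $E'$ along $E$, and symmetrically one on $E$ along $E'$. The first equation of (2) says that $F_t$ is parallel in the $s$-direction.

**1.2 Lemma.** *There is $\varepsilon>0$ with the following properties.*

1. *A holomorphic map $f(w)$ extends to a unique germ of box along $z=0$. If $|f'|\le1/r$ on $|w-w_0|<r$, the box exists for $|z|,|w-w_0|<\varepsilon r$.*
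2. *Let $A_1,A_2\subset\mathbb C$ be convex domains. Let $f_1:A_1\to X$ and $f_2:A_2\to X$ be tangent to $E$ and $E'$, with $f_1(a_1)=f_2(a_2)$ and $\operatorname{diam}(A_\nu)\sup|f_\nu'|<\varepsilon$. Then there is a unique box on $A_1\times A_2$ with $F(\cdot,a_2)=f_1$ and $F(a_1,\cdot)=f_2$. It depends holomorphically on the data in the $C^1$ norm.*

**Proof.** (1) Rescale to $r=1$, and apply the Cauchy–Kovalevskaya theorem to equation (1) in a finite atlas of $X$.

(2) Rescale both diameters to 1 and work in a chart. Put $\Gamma(u,v)=(\partial_v\Pi)u+(\partial_u\Pi')v$. A box satisfies $F_{st}=\Gamma(F_s,F_t)$, which determines its Taylor series from the data. The operator
$$F\longmapsto f_1(s)+f_2(t)-f_1(a_1)+\int_{a_1}^s\!\int_{a_2}^t\Gamma(F_s,F_t)$$
is a contraction on a small $C^1$-ball of holomorphic maps, since the integrand is quadratic in $dF$. Its fixed point depends holomorphically on the data.

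To see that the fixed point is a box, put $\xi=\Pi'F_s$ and $\eta=\Pi F_t$. Then $\xi_t$ is the value at $(u,v)=(F_s,F_t)$ of the bilinear expression $(\partial_v\Pi')u+\Pi'\Gamma(u,v)$. This expression vanishes on $E\times E'$, because a derivative of $\Pi$ exchanges $E$ and $E'$. So $\xi_t$ is linear in $(\xi,\eta)$ with holomorphic coefficients, and likewise $\eta_s$.

Now $\xi(\cdot,a_2)=0$ and $\eta(a_1,\cdot)=0$. By induction $\xi$ and $\eta$ vanish to every order at $(a_1,a_2)$. ∎

**1.3 Lemma** (cf. [OA26a], [OA26b]). *A box on a Hartogs figure, in any affine coordinates, extends to a box on the bidisc.*

**Proof.** It extends meromorphically by (0.6.1). Resolve an indeterminacy point, say $s=t=0$, by blowing up. Near a general point of an exceptional curve, choose coordinates $(a,b)$ in which the curve is $a=0$ and $s=a^m$.

Off the curve, $\Pi\,dF=F_s\,ds$ kills $\partial_b$. By continuity $\Pi\,dF$ kills the tangent vectors of the curve, and so does $\Pi'dF$ by symmetry. Hence every exceptional curve is contracted, and $F$ is holomorphic. ∎

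The next two proofs follow the scheme of [OA26a], where both summands are assumed integrable.

**1.4 Proposition.** *Let $\rho$ be a smooth real function near $0\in\mathbb C^2$ with $\rho(0)=0$ and $\rho_s(0)\rho_t(0)\ne0$. A box on $\{\rho<0\}$ extends to a neighbourhood of $0$.*

**Proof.** After rescaling $s$ and $t$ we have $\rho=\operatorname{Re}z+O(|z|^2+|w|^2)$. By equation (1), $|F_z|\le C|F_w|$ with $C$ depending only on $X$. Choose $c,x_0>0$ such that $Cx_0\le c\sqrt{x_0}$ and such that $\rho<0$ on the discs
$$z=-x,\qquad |w|\le2c\sqrt x\qquad(0<x\le x_0).$$

For $0<\delta\le x\le x_0$, let $a(x)$ be the integral of $F^*\omega$ over the disc $z=-x$, $|w|\le c\sqrt\delta+Cx$. On the real 3-space of the $(x,w)$ write $F^*\omega=e\,dA+dx\wedge\gamma$, where $dA$ is the area form in $w$. Then $|\gamma|\le Ce$. Since $\omega$ is closed,
$$a'(x)=C\oint e\,|dw|+\oint\gamma\ \ge\ 0 .$$
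So the area of $f=F|_{z=-\delta}$ on $|w|\le c\sqrt\delta$ is bounded by a constant $A$ independent of $\delta$.

By [MS12, 4.3.1] there is $\varepsilon_0>0$ such that a holomorphic disc of radius $r$ and area less than $\varepsilon_0$ has derivative at most $1/r$ at its centre. Fix an integer $n>A/\varepsilon_0$. One of the disjoint annuli
$$2r<|w|<6r,\qquad r=3^{-l}c\sqrt\delta/2,\qquad1\le l\le n,$$
has $f$-area less than $\varepsilon_0$. Then $|f'|\le1/r$ for $3r<|w|<5r$.

By (1.2.1), the germ of $F$ along $z=-\delta$ extends to the region $|z+\delta|<\varepsilon r$, $\big||w|-4r\big|<\varepsilon r$. By (1.3) it extends to the bidisc $|z+\delta|<\varepsilon r$, $|w|<4r$. For small $\delta$ we have $\varepsilon r>\delta$, so this bidisc contains $0$. The extension agrees with $F$ near the segment $[-\delta,0)\times\{0\}$, hence on $\{\rho<0\}$ near $0$. ∎

**1.5 Theorem.** *Let $f_1,f_2:\Delta\to X$ be tangent to $E$ and $E'$, with $f_1(0)=f_2(0)$. There is a unique box $F:\Delta^2\to X$ with $F(\cdot,0)=f_1$ and $F(0,\cdot)=f_2$. It depends holomorphically on parameters.*

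**Proof.** By (1.2.2), $F$ exists near the origin. It continues along both axes, since (1.2.2) allows steps of fixed length along an axis however small the transverse disc is.

For $m\geq1$ consider the convex domains $\Omega_\lambda=\{|s|^{2m}+|t|^{2m}<\lambda\}$ with $\lambda<1$. Suppose $F$ is defined on $\Omega_\lambda$. It extends at boundary points on the axes by what we just said, and at all other boundary points by (1.4). By convexity the local extensions glue, so $F$ extends to a larger $\Omega_{\lambda'}$. Hence $F$ extends to $\Omega_1$. Letting $m\to\infty$ gives $\Delta^2$.

For parameters, fix $\tau_0$ and $r<1$. Cover $\{|s|\le r\}$ by finitely many small discs $A_\mu\Subset\Delta$, such that the first contains $0$ and each other one meets an earlier one. Take them so small that the restrictions of $F_{\tau_0}$ satisfy the bounds of (1.2.2) on each cell $A_\mu\times A_\nu$. Solve on these cells in lexicographic order. Each cell takes its data from the axes or from earlier cells, so $F_\tau$ is holomorphic in $\tau$ near $\tau_0$. ∎

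**(1.6)** Applying (1.5) arc by arc, an $E$-path $\alpha$ and an $E'$-path $\beta$ with the same origin span a unique *rectangle* $F:[0,1]^2\to X$. We call $\beta_*\alpha=F(\cdot,1)$ the *transport* of $\alpha$ along $\beta$. Transport preserves holomorphic families and backtracks, and its inverse is transport along $\beta^{-1}$. All this lifts to $\tilde X$.

## 2. The rational quotient

**2.1 Lemma** (cf. [Hö08]). *Let $\pi:U\to Y$ be a proper submersion with rationally connected fibres. The projections of any splitting of $T_U$ preserve $T_{U/Y}$ and descend to a splitting of $T_Y$.*

**Proof.** A fibre $\Phi$ has trivial normal bundle, and $\operatorname{Hom}(T_\Phi,\mathcal O_\Phi)=0$. So the projections preserve $T_{U/Y}$. The induced endomorphisms of $\pi^*T_Y$ are constant on the fibres. ∎

In particular (0.6.5) holds for any number of summands, by induction.

Let $R\subset T_X$ be the saturated foliation defined by the rational quotient, and put $R_I=R\cap E_I$. By (2.1), $R=\bigoplus R_i$. The general leaf of $R$ is a diagonal product $\Phi=\prod\Phi_i$, so every $R_I$ is integrable.

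**2.2 Proposition.** *The sheaf $E_I\oplus R_{I'}$ is integrable.*

**Proof.** We extend Höring's argument for $R=0$ [Hö07]. By flattening, choose a Kähler model $\psi:X\dashrightarrow\bar Z$ of the rational quotient such that no divisor of $X$ is mapped into codimension at least two.

By (2.1), $E_{I'}$ induces a saturated subsheaf $W\subset T_{\bar Z}$. By (0.6.3), $\det W^*$ is pseudo-effective. Outside codimension two in $X$, the map $\psi$ is holomorphic with values in the locus where $W$ is a subbundle. There $d\psi$ induces a generic isomorphism $E_{I'}/R_{I'}\to\psi^*W$.

Hence $L=\det(E_{I'}/R_{I'})^*$ is the sum of $\psi^*\det W^*$ and an effective divisor, and so it is pseudo-effective. But $L$ is the determinant of the conormal sheaf of $E_I\oplus R_{I'}$. Apply (0.6.4). ∎

**2.3 Notation.** Let $U_I$ be the union of the compact rationally connected leaves of $R_I$ that lie in the locus where $R_I$ is a subbundle. It contains $X^*$. By Reeb stability $U_I$ is open, and $U_I\to U_I/R_I$ is a proper submersion onto a manifold.

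**2.4 Proposition.** *An $E_I$-path starting in $U_{I'}$ stays in $U_{I'}$. Transport along it carries paths in a leaf of $R_{I'}$ to paths in a leaf of $R_{I'}$.*

**Proof.** Write $E=E_I$, $E'=E_{I'}$ and $\pi:U_{I'}\to U_{I'}/R_{I'}$. Let $f:\Delta\to X$ be tangent to $E$ with $x=f(0)\in U_{I'}$, and let $\Phi$ be the fibre of $\pi$ through $x$.

By (2.1), for small $s$ we can lift $\pi f(s)$ along $E$ from every point of $\Phi$. This gives a map $F(s,b)$, $b\in\Phi$, tangent to $E$ in $s$ and to $E'$ in $b$.

By (1.5) the whole disc $f$ can be transported along any path in $\Phi$ from $x$ to $b$. The result agrees with $F(\cdot,b)$ for small $s$, so it is independent of the path. Thus $F$ extends holomorphically to $\Delta\times\Phi$, with the same tangencies.

Fix $s$ and put $\iota=F(s,\cdot)$. Bott transport identifies $\iota^*E'$ with $E'|_\Phi$. By (2), it identifies $d\iota$ with the inclusion of $T_\Phi$. So $\iota$ is an immersion with normal bundle
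$$\iota^*E\ \oplus\ (E'|_\Phi/T_\Phi).$$
The second summand is trivial by (2.1). The first has a holomorphic connection, because $\iota$ is tangent to $E'$, so it is trivial too.

Apply Kodaira's theorem [Kd62] in an étale tubular neighbourhood of $\iota$. Since $H^1(\Phi,\mathcal O)=0$, we obtain a proper submersion $\mathcal U\to T$ with central fibre $\Phi$, and a local biholomorphism $\mathcal U\to X$ extending $\iota$.

The fibres are rationally connected, so they are tangent to $R$ by (0.6.2). By (2.1), $\Pi$ acts on $T_{\mathcal U/T}$ as a projection. It is zero on the central fibre, hence everywhere. Comparing ranks, $T_{\mathcal U/T}$ is the pull-back of $R_{I'}$. Thus $R_{I'}$ is a subbundle near $\iota(\Phi)$, and $\iota(\Phi)$ is a compact rationally connected leaf through $f(s)$. Both assertions follow. ∎

**2.5 Corollary.** *Put $X^\circ=U_{\{1,\dots,k\}}$. Then $X^\circ=\bigcap_iU_i=U_I\cap U_{I'}$ for every $I$.*

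**Proof.** The leaves of $R$ in $X^\circ$ are diagonal products, so $X^\circ\subset U_I$ for all $I$.

Conversely let $I,J$ be disjoint. By (2.4), $U_I\cap U_J$ is a union of leaves of $R_I$ and also of leaves of $R_J$. The foliation $R_{I\cup J}$ descends to $(U_I\cap U_J)/R_J$, where its leaves are étale images of leaves of $R_I$. So the leaves of $R_{I\cup J}$ in $U_I\cap U_J$ are compact, and rationally connected by [GHS03]. Hence $U_I\cap U_J\subset U_{I\cup J}$. ∎

## 3. The factors

From now on we work on $\tilde X$. The compact leaves above are simply connected, so they lift. Fix a base point $x_0\in X^*$.

In this section we also fix $i$, and put
$$E=E_i,\quad E'=E_i',\quad R'=R_{\{i\}'},\quad U=U_{\{i\}'},\quad \pi:U\to Y=U/R'.$$
By (2.1) and (2.2), $T_Y=\bar E\oplus\bar E'$, where $E\simeq\pi^*\bar E$ and $\bar E$ is integrable.

**3.1 Definition.** For $x\in U$, let $M_i(x)$ be the universal cover of the leaf of $\bar E$ through $\pi(x)$, based at $\pi(x)$. Put $M_i=M_i(x_0)$.

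By (2.4) and the properness of $\pi$, the $i$-paths $\alpha$ from $x$ correspond bijectively to the paths in $M_i(x)$ from the base point. The correspondence respects holomorphic families. Write $[\alpha]\in M_i(x)$ for the end point.

Let $M_i^\circ(x)$ be the set of $[\alpha]$ with $\alpha(1)\in X^\circ$; by (2.5) this means $\alpha(1)\in U_i$. It is fibred by the lifts of the factors $\Phi_i$ of the leaves of $R$. This defines $q_i:M_i^\circ\to Z_i$. The set $M_i^\circ$ is dense, since it contains the nonempty Zariski open set lying over $\pi(X^*)$. So $M_i$ is a factor in the sense of (0.3).

A zigzag $\gamma$ from $x$ to $x'$ carries $i$-paths from $x$ to $i$-paths from $x'$. Along an $E'$-path use (1.6), and along an $i$-path put $\gamma_*\alpha=\gamma^{-1}\alpha$. By induction on the pieces of $\gamma$,
$$\gamma_*\alpha=\delta\,(\beta_*\alpha),\tag{3}$$
where $\beta$ is an $E'$-path and $\delta$ an $i$-path, both depending only on $\gamma$. By gluing rectangles, the two ways around a rectangle give the same transport.

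**3.2 Proposition.** *For any zigzag $\gamma$ with ends $x,x'\in U$, transport induces a biholomorphism $\gamma_*:M_i(x)\to M_i(x')$. It carries $M_i^\circ(x)$ to $M_i^\circ(x')$ and fibres to fibres.*

**Proof.** For an $i$-path this is a change of base point.

(a) Let $\beta$ be an $E'$-path inside $U$. Here the argument is that of [BH84]. In a foliated chart for $\bar E$, the bundle $\bar E'$ is a connection over the transversal. So $\pi\beta$ defines a germ of biholomorphism between the leaves at its two ends.

The rectangle $F$ spanned by an $i$-path $\alpha$ and by $\beta$ lies in $U$, by (2.4). The germs defined by the paths $\pi F(s,\cdot)$ continue the first germ along $\pi\alpha$, and they map $\pi\alpha$ to $\pi(\beta_*\alpha)$. By the monodromy theorem we get a holomorphic map $M_i(x)\to M_i(x')$. It depends only on $\pi\beta$, and $\beta^{-1}$ gives its inverse.

(b) Now let $\gamma$ be arbitrary. Move it as in (0.2.2), and reconnect it to $x$ and $x'$ by short zigzags in $U$. This gives a holomorphic family $\gamma_\tau$ with fixed ends.

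For a dense set of $\tau$, all corners of the moved zigzag lie in $X^*$. Each of its $E'$-arcs then lies in a holomorphic disc which leaves $X^*$ only on a discrete set. By (1.5), we may divert the arc inside this disc without changing the transport. The $i$-arcs lie in $U$ by (2.4). So (a) applies for these $\tau$.

Suppose $[\alpha]=[\alpha']$. The holomorphic maps $\tau\mapsto[\gamma_{\tau*}\alpha]$ and $\tau\mapsto[\gamma_{\tau*}\alpha']$ agree on a dense set, hence everywhere. So $\gamma_*$ is well defined on $M_i(x)$. It is holomorphic because transport preserves holomorphic families, and $\gamma^{-1}$ gives its inverse.

The last assertion follows from (3) and from (2.4) with $I'=\{i\}$. ∎

**3.3 Proposition.** *If $\gamma$ is a closed zigzag in $\tilde X$ at $x_0$, then $\gamma_*\in G_i$.*

**Proof.** Backtracks act trivially on $M_i$. So by (0.2.3) it suffices to prove the following: if $\gamma_\tau$ is a connected holomorphic family of closed zigzags at $x_0$ and $[\alpha]\in M_i^\circ$, then $\gamma_{\tau*}[\alpha]$ stays in one fibre of $q_i$.

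Let $y_\tau$ be the end point of $\gamma_{\tau*}\alpha$. It is joined to $x_0$ by a holomorphic family of $E$-paths. These lie in $U$, where $E\oplus R'$ is a regular foliation. Hence $\partial_\tau y_\tau\in E\oplus R'$.

By (3), $y_\tau$ is also joined to $\alpha(1)\in U_i$ by a holomorphic family of $E'$-paths. These lie in $U_i$, where $E'\oplus R_i$ is a regular foliation. Hence $\partial_\tau y_\tau\in E'\oplus R_i$.

The intersection of these two bundles is $R$. So $y_\tau$ stays in one leaf of $R$, as required. ∎

**3.4 Definition.** Let $x\in\tilde X$ be any point. An *$i$-frame* at $x$ is a map
$$\phi:\{i\text{-paths from }x\}\to M_i,\qquad\phi(\alpha)=g[\gamma_*\alpha],$$
where $g\in G_i$ and $\gamma$ is a zigzag from $x$ to $x_0$. If $x\in U$, we regard $\phi$ as an isomorphism $M_i(x)\to M_i$.

By (3.3), $G_i$ acts simply transitively on the $i$-frames at $x$. The families of (0.2.1) give local sections with holomorphic transition maps. So the $i$-frames form a holomorphic principal $G_i$-bundle over the whole of $\tilde X$. Frames are transported along a zigzag $\gamma$ by $\phi\mapsto\phi\circ(\gamma^{-1})_*$.

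The *development* of an $i$-path $\alpha$ by $\phi$ is the path $\lambda\mapsto\phi(\alpha|_{[0,\lambda]})$ in $M_i$. It starts at the point $m(\phi)=\phi(\text{constant path})$.

**3.5 Lemma.** *Development is a bijection from the $i$-paths issuing from $x$ onto the paths in $M_i$ issuing from $m(\phi)$. It respects holomorphic families in both directions. Moreover $m(\phi)\in M_i^\circ$ if and only if $x\in U_i$.*

**Proof.** By (3), development is composed of $\beta_*$, the correspondence of (3.1) at $\beta(1)\in U$, a change of base point, and $g$. Each of these is a bijection respecting holomorphic families. Finally $m(\phi)=g[\delta]$, and $\delta(1)=\beta(1)$ lies in $U_i$ exactly when $x$ does, by (2.4). ∎

## 4. The twisted product

**4.1 Theorem.** *The manifold $\tilde X$, with its splitting, is a twisted product of $M_1,\dots,M_k$.*

**Proof.** We construct a principal $G$-bundle $P$ over $\tilde X$, and show that it is also a principal $G$-bundle over $M$ for a second action.

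**(4.1.1) Rolling.** Let $P$ be the set of $p=(x,\phi_1,\dots,\phi_k)$, where $\phi_i$ is an $i$-frame at $x$. It is a principal $G$-bundle over $\tilde X$ for the left action $g\cdot p$ given by composition. Define $m:P\to M$ by $m(p)=(m(\phi_i))_i$. Let $p_0$ be the tautological point over $x_0$.

An $i$-path $c$ in $M$ from $m(p)$ is the development by $\phi_i$ of a unique $i$-path from $x$. Let $c*p$ be the transport of $p$ along the latter. Rectangles carry constant paths to constant paths, so the other coordinates of $m$ do not move, and $m(c*p)=c(1)$.

Iterating, we define $c*p$ for every zigzag $c$ in $M$ from $m(p)$. This operation is holomorphic in families. By the definition of frames, every point of $P$ has the form $g\cdot(c*p_0)$.

**(4.1.2) The picture over $X^\circ$.** By (3.5) and (2.5), the set $P^\circ=m^{-1}(M^\circ)$ is the part of $P$ over $X^\circ$. Let $\psi:X^\circ\to\mathcal Z$ be the leaf space of $R$, and let $T_{\mathcal Z}=\bigoplus W_i$ be the splitting given by (2.1).

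Consider a fibre $\Phi=\prod\Phi_i$ over $z\in\mathcal Z$. Its image in the space $Y$ of Section 3 is $\Phi_i$, which is simply connected. So transport inside $\Phi$ canonically identifies all the $M_i(x)$, $x\in\Phi$. Call the result $M_i(z)$. Thus the bundle of $i$-frames descends to a principal $G_i$-bundle $Q_i$ on $\mathcal Z$.

*Transport of $M_i(z)$ along an $E_i$-path or an $E_i'$-path in $X^\circ$ depends only on the image of the path in $\mathcal Z$.*

Two $E_i$-paths with the same image become, in $Y$, homotopic inside their leaf with ends moving in the fibres. This settles the first case. For an $E_i'$-path, the image in $Y$ is determined by its origin and by the image in $\mathcal Z$, since $\bar E'$ maps isomorphically to $\bigoplus_{j\neq i}W_j$. To change the origin, span a rectangle with a path in $\Phi_i$. By (2.4) both $E_i$-sides lie in fibres of $\psi$, and the two $E_i'$-sides have the same image in $\mathcal Z$. The two ways around the rectangle give the same transport, which proves the claim.

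Let $Q\to\mathcal Z$ be the fibre product of the $Q_i$. An element $\phi\in Q_z$ maps $\Phi=\prod\Phi_i$ isomorphically onto a fibre of $q:M^\circ\to Z$. The point $\zeta(z)\in Z$ under this fibre is independent of $\phi$, since $G$ preserves the fibres. Therefore
$$P^\circ=M^\circ\times_ZQ,\qquad g\cdot(u,\phi)=(gu,g\phi).\tag{4}$$

If an $i$-path $\alpha$ in $X^\circ$ develops to $c$, then $\zeta\psi\alpha=qc$. Since $c$ is arbitrary, $d\zeta$ maps $W_i$ onto $T_{Z_i}$. Both have rank $\operatorname{rk}E_i-\operatorname{rk}R_i$. So $\zeta$ is a local biholomorphism respecting the splittings. For a zigzag $c$ in $M^\circ$ we obtain
$$c*(u,\phi)=(c(1),\phi'),\tag{5}$$
where $\phi'$ is the transport of $\phi$ along the lift of $qc$ to $\mathcal Z$.

**(4.1.3) The second action.** For $g\in G$, choose a path $g_\lambda$ as in (0.4) and put
$$T_gp=(g_\lambda m(p))*p,\qquad p\,g=g^{-1}\cdot T_gp .$$
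Then $m(pg)=m(p)$. On $P^\circ$, formulas (4) and (5) give
$$T_g(u,\phi)=(gu,\phi),\qquad(u,\phi)\,g=(u,g^{-1}\phi).$$
So on $P^\circ$ the definitions are independent of $g_\lambda$, the map $T$ is an action, and $pg$ is a right action commuting with zigzags in $M^\circ$.

These identities hold on all of $P$. Indeed, any $p$ belongs to the holomorphic family $p_u=\sigma_u*p$, where $u=m(p_u)$ runs through an open set, and $M^\circ$ is dense. For the commutation with a short $i$-arc $c$, put $c$ in a family $c_u$ with origin $u$. The identity
$$c_u|_{[0,\lambda]}*(p_ug)=(c_u|_{[0,\lambda]}*p_u)\,g$$
holds for $u\in M^\circ$ and small $\lambda$. Both sides are holomorphic in $(u,\lambda)$, so it always holds.

Note also that $g\cdot p=(T_gp)g^{-1}$, as in (0.4).

**(4.1.4) The map $m$ is a principal bundle.** Let $u_0=m(p_0)$ and $z_0=\psi(x_0)$. By (4), the fibre $m^{-1}(u_0)$ is the disjoint union of the free orbits $Q_z$, where $z$ runs through the discrete set $\zeta^{-1}(q(u_0))$.

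If $c$ is a closed zigzag at $u_0$, then $c*p_0$ lies in some $Q_{z(c)}$. The point $z(c)$ is constant in connected holomorphic families and is unchanged by backtracks. Since $M$ is simply connected, (0.2.3) gives $z(c)=z_0$.

Every point of $P$ has the form
$$g\cdot(c*p_0)=\big(T_g(c*p_0)\big)g^{-1}=(c'*p_0)\,g^{-1}$$
for some zigzag $c'$. If the point lies over $u_0$, then $c'$ is closed. Hence $m^{-1}(u_0)=Q_{z_0}$ is a single free orbit.

Near any point of $M$, choose a holomorphic family of zigzags $c_u$ from $u_0$ to $u$. Then $(u,p)\mapsto c_u*p$, for $p\in Q_{z_0}$, is an equivariant local trivialisation of $m$. It is holomorphic in both directions. So $m:P\to M$ is a principal $G$-bundle, and $*$ is a connection on it. By (4), it follows that $\zeta:\mathcal Z\to Z$ is an isomorphism.

**(4.1.5) The bundles $P_i$.** Let $\hat P_i$ be the $G_i$-component of $P\to M$. By (4) and (5), over $M^\circ$ it is the pull-back of $Q_i$ with its connection.

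The holonomy of $Q_i$ along a small closed $i$-path is trivial, since transport along $i$-paths is a change of base point in a leaf. It is also trivial around a small coordinate rectangle in directions $i$ and $j\ne i$. To see this, lift two adjacent sides to $X^\circ$ and span a rectangle for $E_i\oplus E_i'$. It projects onto the given one, and (4.1.2) applies.

Hence the contraction of the curvature of $\hat P_i$ with $T_{M_i}$ vanishes on $M^\circ$, and so everywhere. Since $M_i$ is simply connected, transport along $M_i$ identifies $\hat P_i$, with its connection, with the pull-back of its restriction $P_i$ to the slice $\prod_{j\ne i}M_j$ through $u_0$. These $P_i$ form a twist, and $\tilde X=P/G$ is its twisted product. ∎

**4.2 End of the proof of the Theorem.** Assertion (1) and the flatness criterion follow from (0.5) and $\mathcal Z=Z$.

Suppose $P_i$ is flat. Its base is simply connected, so it is trivial with the trivial connection. Let $h_i(p)\in G_i$ be the resulting coordinate. The point $h_i(p)\,m_i(p)\in M_i$ is invariant under $p\mapsto g\cdot p$, so we get a holomorphic map $\tilde X\to M_i$.

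This map is constant along $j$-paths for $j\ne i$. Every path in $M_i$ lifts to an $i$-path with prescribed origin. So the map is a submersion with kernel $E_i'$, and lifting the rays of a coordinate ball trivialises it holomorphically. ∎

**4.3 Proof of the Corollary.** Put $d_i=\dim Z_i$, so that $d=\sum d_i$. Over a dense open set, $P_i$ comes from a base of dimension $d-d_i$. So $P_i$ is flat if $d-d_i\le1$. It is also flat if $R_i=0$, since then $G_i$ is trivial.

(1) All the $P_i$ are flat. Hence $P=M\times G$ and $\tilde X=M$ diagonally.

(2) If $E_2=E_1'$ is integrable, then $P_1$ is trivial, and $\tilde X=P_2\times_{G_2}M_2\to M_1$.

(3) If neither summand is integrable, then $d_1,d_2\ge2$ and $R_1,R_2\neq0$. So $d\ge4$ and $\dim X\ge6$. ∎

## 5. Sharpness

**5.1 Example.** Following [Be00], let $X=A\times\mathbb P_1$ with $A$ an abelian surface. Put $L=T_{\mathbb P_1}$ and $H=\langle\partial_1+\xi,\partial_2+\eta\rangle$, where $\xi,\eta$ are non-commuting vector fields on $\mathbb P_1$. Then $d=2$ and $H$ is not integrable.

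On $X\times X$, neither $H\boxplus L$ nor its complement $L\boxplus H$ is integrable. Here $d=4$ and the dimension is 6.

**5.2 Example.** *There is a $\mathbb P_1$-bundle $X$ over a projective surface $S$ such that $T_{X/S}$ is a direct summand of $T_X$ and $\tilde X$ is not a product.* Nothing above depends on this example.

(a) *The surface.* Let $C$ be the genus 2 curve $w^6=\lambda(\lambda-1)$. The divisors $D_0,D_\infty$ of zeros and poles of $w$ are canonical. Let $f:S\to C$ be the relatively minimal model of the genus 2 family
$$y^3=x(x-1)/(x-\lambda),$$
with $\mu_3$ acting on $y$. It is semistable. The stable fibres over $D_0$ are two rational curves meeting in three points, and those over $D_\infty$ are two elliptic curves meeting once.

The vanishing cycles over $D_0$ are the lifts of loops around $\{0,\lambda\}$ and $\{\lambda,1\}$. Killing these two loops reduces the orbifold fundamental group of the $x$-line to $\mu_3$. So $\pi_1(F)\to\pi_1(S)$ is trivial for a smooth fibre $F$.

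(b) *A vanishing criterion.* Let $\chi\ne1$ be a character of $\mu_3$. Consider the eigenforms $y\,dx/(x(x-1))$ and $dx/(y(x-\lambda))$ as sections of $f_*\omega_{S/C}$. Each has divisor $D_\infty$ and has nonzero residues at the nodes over $D_0$. Hence
$$(R^1f_*\mathcal O_S)_\chi\simeq K_C^{-1},\qquad(f_*\Omega^1_{S/C})_\chi\simeq\mathcal O_C .$$
The Kodaira–Spencer map $(f_*\Omega^1_{S/C})_\chi\to K_C\otimes(R^1f_*\mathcal O_S)_\chi$ is nonzero, since the maps for $\chi$ and $\bar\chi$ are transposes and $f$ is not isotrivial. It is therefore an isomorphism.

So $(f_*\Omega^1_S)_\chi=0$ and $(R^1f_*\Omega^1_S)_\chi=(R^1f_*\Omega^1_{S/C})_\chi$. The latter is a quotient of $f_*\mathcal O_\Sigma$, where $\Sigma$ is the reduced set of nodes.

Let $\mathcal B$ be a vector bundle on $C$. By Leray and base change, a class in $H^1(S,\Omega^1_S\otimes f^*\mathcal B)_\chi$ vanishes if its integrals over the components of the singular fibres vanish. Only the rational components matter, since the elliptic ones are $\mu_3$-invariant.

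(c) *The bundle.* Let $(J,\nabla)$ be the flat uniformising bundle of $C$, an extension of $K_C^{-1/2}$ by $K_C^{1/2}$. Let $K_C\simeq\mathfrak n\subset\mathfrak b\subset\operatorname{End}_0J$ be the nilpotent and Borel subbundles. Then $H^1(S,f^*\mathfrak n)_\chi=H^0(C,\mathcal O_C)$. Represent a generator by a $(0,1)$-form $e$ of character $\chi$. Its class is nonzero on every smooth fibre.

The form $\nabla^{1,0}e$ is $\bar\partial$-closed and $\mathfrak b$-valued, and it is exact on fibre components. By (b), $\bar\partial A_1=-\nabla^{1,0}e$ for some $\mathfrak b$-valued $(1,0)$-form $A_1$ of character $\chi$.

The form $[e,A_1]$ is $\mathfrak n$-valued of character $\chi^2$, and it is $\bar\partial$-closed because $[e,e]=0$. On a rational component write $e=\bar\partial u$ with $u$ valued in $\mathfrak n$. Then $A_1=\partial u$ there, so $[e,A_1]$ restricts to zero. By (b), $\bar\partial A_2=-[e,A_1]$ for some $\mathfrak n$-valued $(1,0)$-form $A_2$.

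Since $[e,A_2]=0$, the connection $\nabla+e+A_1+A_2$ has curvature of type $(2,0)$. So it is a holomorphic connection on $\mathcal E=(f^*J,\bar\partial+e)$. On $X=\mathbb P(\mathcal E)$ it provides a complement to $T_{X/S}$.

(d) *The universal cover.* On a smooth fibre $F$, the bundle $\mathcal E$ is a non-split extension of $\mathcal O_F$ by itself. By (a), the nontrivial ruled surfaces $\mathbb P(\mathcal E|_F)$ lift to $\tilde X$.

Suppose $\tilde X=A\times B$ with $\dim A=1$. If $A=\mathbb P_1$, the curves $A\times\{b\}$ are the fibres over $\tilde S$, since $S$ is not uniruled. The $\mathbb P_1$-bundle $\tilde X\to\tilde S$ would then be trivial, which it is not. Otherwise $A$ is Stein, and each lifted ruled surface is a slice $\{a\}\times B$. All smooth fibres of $f$ would then be isomorphic, which is also false. ∎

## References

[Be00] Beauville, A.: Complex manifolds with split tangent bundle. Complex analysis and algebraic geometry, 61–70. de Gruyter 2000

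[BH84] Blumenthal, R.; Hebda, J.: Ehresmann connections for foliations. Indiana Univ. Math. J. 33 (1984)

[BPT06] Brunella, M.; Pereira, J.V.; Touzet, F.: Kähler manifolds with split tangent bundle. Bull. Soc. Math. France 134 (2006)

[Ca04] Campana, F.: Orbifolds, special varieties and classification theory, with its appendix. Ann. Inst. Fourier 54 (2004)

[CaP25] Cao, J.; Păun, M.: Remarks on relative canonical bundles and algebraicity criteria for foliations in Kähler context. arXiv:2502.02183

[CP02] Campana, F.; Peternell, Th.: Projective manifolds with splitting tangent bundle, I. Math. Z. 241 (2002). Numbering as in arXiv:math/0101198

[De02] Demailly, J.-P.: On the Frobenius integrability of certain holomorphic $p$-forms. Complex geometry (Göttingen 2000). Springer 2002

[Dr00] Druel, S.: Variétés algébriques dont le fibré tangent est totalement décomposé. J. reine angew. Math. 522 (2000)

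[GHS03] Graber, T.; Harris, J.; Starr, J.: Families of rationally connected varieties. J. Amer. Math. Soc. 16 (2003)

[Hö07] Höring, A.: Uniruled varieties with split tangent bundle. Math. Z. 256 (2007)

[Hö08] Höring, A.: The structure of uniruled manifolds with split tangent bundle. Osaka J. Math. 45 (2008)

[Hö26] Höring, A.: Fano varieties with split tangent sheaf. arXiv:2602.15427

[Iv92] Ivashkovich, S.: The Hartogs-type extension theorem for meromorphic maps into compact Kähler manifolds. Invent. Math. 109 (1992)

[Kd62] Kodaira, K.: A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds. Ann. Math. 75 (1962)

[Ko96] Kollár, J.: Rational curves on algebraic varieties. Springer 1996

[MS12] McDuff, D.; Salamon, D.: $J$-holomorphic curves and symplectic topology, 2nd ed. Amer. Math. Soc. 2012

[OA26a] OpenAI: Universal-cover splitting for compact Kähler manifolds. Preprint, September 2026, github.com/openai/math

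[OA26b] OpenAI: Integrability of split tangent bundles on rationally connected manifolds. Preprint, September 2026, github.com/openai/math

[Ou25] Ou, W.: A characterization of uniruled compact Kähler manifolds. arXiv:2501.18088
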